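\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}

\title{Spanning Subgraphs of Sparse Random Graphs are Easy to Count}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic fully polynomial approximation scheme for the number of embeddings of a graph $H$ in $G(n,p)$. For fixed $\Delta$ and $\gamma>0$ and any $p\ge n^{-2/(\Delta+1)+\gamma}$, with high probability it is correct for every $n$-vertex graph $H$ of maximum degree at most $\Delta$. This settles the bounded-degree case of the problem of counting embeddings in random graphs, for which F\"urer and Kasiviswanathan~\cite{FK} needed a decomposition of $H$ of bounded width. For Hamilton cycles we obtain a randomized scheme for all $p\ge C\log n/n$. The same argument shows that the largest zero of $\per(zJ+W)$, for a complex Gaussian matrix $W$, has order $\sqrt{\log n/n}$. This improves the upper bound $n^{-1/3+o(1)}$ of Koehler and Leung~\cite{KL}.
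\end{abstract}

\maketitle

\section*{Declaration on the usage of generative AI}
This manuscript, including its proofs, was produced by an AI model. It has not been checked by a human reader.

\section{Introduction}
Counting the copies of one graph in another is a basic algorithmic problem. Perfect matchings in bipartite graphs can be counted approximately in polynomial time~\cite{JSV}. For Hamilton cycles or triangle factors, however, it is NP-hard even to decide whether the count is zero. One therefore looks for algorithms that succeed on almost all inputs, a line of questions promoted by Frieze and McDiarmid~\cite{FM}. A \emph{fully polynomial approximation scheme} takes $\eps\in(0,1)$ and returns the count within a factor $\e^{\eps}$, in time polynomial in $1/\eps$ and the number $n$ of vertices. A randomized scheme must do so with probability at least $3/4$.

Randomized schemes for Hamilton cycles are known in dense random digraphs~\cite{FS,Rasmussen}, in graphs of large minimum degree~\cite{DFJ}, and in random regular graphs~\cite{FJMRW}. In the binomial random graph $G(n,p)$ with $p\gg n^{-1/2}$, Janson~\cite{Janson} showed that the number of edges typically determines the number of Hamilton cycles up to a factor $1+o(1)$. Near the threshold $\log n/n$, Glebov and Krivelevich~\cite{GK} estimated this number up to a factor $\e^{o(n)}$.

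F\"urer and Kasiviswanathan~\cite{FK} took up the general problem. For graphs $H$ and $G$, let $\emb(H,G)$ be the number of injections $V(H)\to V(G)$ that send edges to edges. They gave a randomized scheme for $\emb(H,G)$ that works for almost all $G$, provided that $H$ has what they call an ordered bipartite decomposition of bounded width. This covers bounded-degree forests and grids of bounded width, but it excludes the square grid. To our knowledge, the problem for arbitrary $H$ of bounded degree has remained open even in $G(n,1/2)$.

We solve this problem, and the solution extends to sparse random graphs. The \emph{$1$-density} of $H$ is the maximum of $e(F)/(v(F)-1)$ over its subgraphs $F$ with at least two vertices. For $d\ge1$, which may depend on $n$, let $\cH(n,\Delta,d)$ be the family of graphs on a fixed $n$-element set $V$ with maximum degree at most $\Delta$ and $1$-density at most $d$. Smaller graphs are included by adding isolated vertices. Logarithms are natural. Running times count arithmetic operations, evaluations of the exponential function, and tosses of biased coins.

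\begin{theorem}\label{thm:main}
For every $\Delta$ there are a constant $C$ and a deterministic algorithm with the following property. Let $n$ be sufficiently large, let $d\ge 1$ and $L\ge C$, and suppose that
\[
 p=L\left(\frac{\log^2 n}{n}\right)^{1/d}\le1 .
\]
With probability at least $1-1/n$, the graph $G\sim G(n,p)$ is such that, for every $H\in\cH(n,\Delta,d)$ and every $\eps\in(0,1)$, the algorithm on input $(G,H,p,L,\eps)$ returns $\emb(H,G)$ within a factor $\e^\eps$ in time
\[
 (n/\eps)^{C\log n/\log L}.
\]
If $H$ is fixed before $G$ is sampled, then $\log^2n$ may be replaced by $\log n$.
\end{theorem}

The scheme is fully polynomial whenever $p\ge n^{-1/d+\gamma}$ for a fixed $\gamma>0$. Square grids are covered by $d=2$, and all graphs of maximum degree at most $\Delta$ are covered by $d=(\Delta+1)/2$. The resulting exponent $2/(\Delta+1)$ is that of the threshold for a $K_{\Delta+1}$-factor to exist at all~\cite{JKV}. The proof also shows that the counts in Theorem~\ref{thm:main} are positive. Simultaneous existence, or universality, has its own literature; see~\cite{FKL,FN} and the recent container arguments in~\cite{Cont1,Cont2}. Our concern is the value of the count.

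For Hamilton cycles and trees, randomization gives polynomial time within a constant factor of the connectivity threshold.

\begin{theorem}\label{thm:ham}
For every $\Delta\ge2$ there are a constant $C$ and a randomized algorithm with the following property. Let $H$ be the $n$-vertex cycle or an $n$-vertex forest of maximum degree at most $\Delta$, and let $p\ge C\log n/n$. With probability $1-o(1)$ over $G\sim G(n,p)$, the algorithm, given $p$, is a fully polynomial randomized approximation scheme for $\emb(H,G)$.
\end{theorem}

Our argument allows complex weights, and so it also applies to random permanents. Let $W$ be an $n\times n$ matrix of independent standard complex Gaussians, and let $J$ be the all-ones matrix. Aaronson and Arkhipov~\cite{AA} conjectured that $\per W$ is hard to approximate. Eldar and Mehraban~\cite{EM} asked how small a mean $\mu$ makes $\per(\mu J+W)$ easy, and they related this to the largest modulus $\rho(W)$ of a zero of $z\mapsto\per(zJ+W)$. Their quasipolynomial algorithm allows $\mu$ to be an inverse power of $\log\log n$, and Ji, Jin and Lu~\cite{JJL} reached an inverse power of $\log n$. The best result known to us is due to Koehler and Leung~\cite{KL}. They proved that typically $\rho(W)\le n^{-1/3+o(1)}$, while most zeros have modulus of order $n^{-1/2}$. We close this gap.

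\begin{theorem}\label{thm:per}
There is an absolute constant $C$ such that the following hold.
\begin{enumerate}
\item[(a)] With probability $1-o(1)$, we have $\rho(W)\le C\sqrt{\log n/n}$. On this event, a logarithm of $\per(\mu J+W)$ can be computed deterministically with error at most $\eps$ in time $n^{O(\log(n/\eps))}$ if $|\mu|\ge2C\sqrt{\log n/n}$, and in time polynomial in $n/\eps$ if $|\mu|\ge n^{-1/2+\gamma}$ for a fixed $\gamma>0$.
\item[(b)] For every $\delta>0$, we have $\Pr\bigl(\rho(W)\le\delta\sqrt{\log n/n}\bigr)\le4\delta^2+n^{-1/4}$.
\end{enumerate}
\end{theorem}

The algorithms use Barvinok's interpolation method~\cite{Barvinok}, so the task is to show that a random polynomial $Q$ has no zeros in a large disc. Equivalently, all Taylor coefficients of $1/Q$ must decay exponentially. No such bound can hold for their moments, since $Q$ has a small zero with positive probability.

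We get around this with the idea that Chen and Wang~\cite{CW} used to prove that random permutations of quadratic length are universal. They cut each target into tuples of length $O(\log n)$, whose tests overlap little. They take a union bound over the short tuples alone, and recover every long target deterministically. Our long objects are the heaps that index the terms of $1/Q$. We cut each heap into segments of height $O(\log n)$. A segment uses each vertex only $O(\log n)$ times, which is enough for a moment estimate. A union bound over segments then controls heaps of every height. The cuts are made at thin layers, so that gluing the segments costs little.

\section{Heaps and zeros}\label{sec:heaps}
Fix a graph $H$ on $V$ and complex numbers $a_{xy}=a_{yx}$ indexed by the pairs of distinct elements of $[n]=\{1,\dots,n\}$. A \emph{layer} is a pair $X=(F,\phi)$, where $F\subseteq H$ is a possibly empty subgraph without isolated vertices and $\phi\colon V(F)\to[n]$ is injective. Its size, support and weight are
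\[
 v(X)=v(F),\qquad \supp X=\bigl(V(F),\phi(V(F))\bigr),\qquad
 w(X)=n^{-v(F)}\prod_{uu'\in E(F)}a_{\phi(u)\phi(u')}.
\]
Define
\[
 Q_H(z)=\sum_X w(X)z^{v(X)}=\sum_{j=0}^n q_jz^j ,
\]
so that $q_0=1$. Suppose that $G$ is a graph on $[n]$ and
\begin{equation}\label{eq:centre}
 a_{xy}=p^{-1}\mathbf 1_{\{xy\in E(G)\}}-1 .
\end{equation}
Expanding $\prod_{uu'\in E(H)}(1+a_{\phi(u)\phi(u')})$ and summing over the bijections $\phi\colon V\to[n]$ gives
\begin{equation}\label{eq:emb}
 \emb(H,G)=p^{e(H)}\sum_{j=0}^n (n-j)!\,n^jq_j .
\end{equation}

The \emph{pieces} of a layer $X=(F,\phi)$ are its restrictions to the components of $F$, and $c(X)$ denotes their number. Let $B=(S,T)$ with $S\subseteq V$ and $T\subseteq[n]$. A piece \emph{meets} $B$ if one of its vertices lies in $S$ or has its image in $T$. A layer \emph{rests on} $B$ if each of its pieces meets $B$. A \emph{heap over $B$} is a finite, possibly empty, sequence $\Pi=(X_1,\dots,X_h)$ of nonempty layers in which $X_1$ rests on $B$ and $X_i$ rests on $\supp X_{i-1}$ for $i\ge2$. Its size and weight are
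\[
 v(\Pi)=\sum_i v(X_i),\qquad w(\Pi)=\prod_i(-1)^{c(X_i)}w(X_i).
\]
Let $Q_H^B$ be the part of the sum defining $Q_H$ that comes from layers with no piece meeting $B$. The next identity is due to Cartier and Foata~\cite{CF} and Viennot~\cite{Viennot}. We include the short proof.

\begin{lemma}\label{lem:heaps}
As formal power series, $Q_H^B(z)/Q_H(z)=\sum_\Pi w(\Pi)z^{v(\Pi)}$, where $\Pi$ ranges over the heaps over $B$. In particular, for $B=(V,[n])$ this sum equals $1/Q_H(z)$.
\end{lemma}

\begin{proof}
Inclusion--exclusion over the pieces that meet $B$ gives
\[
 Q_H^B(z)=\sum_{X\text{ rests on }B}(-1)^{c(X)}w(X)z^{v(X)}Q_H^{\supp X}(z).
\]
The empty layer contributes $Q_H(z)$, and every other term is divisible by $z$. Divide by $Q_H(z)$ and iterate.
\end{proof}

We also need two classical facts about zeros. Write $(N)_j=N!/(N-j)!$.

\begin{lemma}\label{lem:szego}
If $\sum_{j=0}^N f_jz^j$ has no zero in $|z|<R$, then $\sum_{j=0}^N f_jz^j/(N)_j$ has no zero in $|z|<RN/4$.
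\end{lemma}

\begin{proof}
Szeg\H{o}'s composition theorem~\cite{Szego} states that if $\sum_{j=0}^N\binom Nj\alpha_jz^j$ and $\sum_{j=0}^N\binom Nj\beta_jz^j$ have no zeros in $|z|<R_1$ and $|z|<R_2$ respectively, then $\sum_{j=0}^N\binom Nj\alpha_j\beta_jz^j$ has none in $|z|<R_1R_2$. Take $\beta_j=1/(N)_j$, so that the second polynomial is $\sum_{j\le N}z^j/j!$. For $|z|\le N/4$ it differs from $\e^z$ by at most $(N/4)^N/N!\le(\e/4)^N<\e^{-N/4}$, so it does not vanish.
\end{proof}

\begin{lemma}[{see \cite[Section~2.2]{Barvinok}}]\label{lem:taylor}
Let $f$ be a polynomial of degree at most $N$ with $f(0)=1$ and no zero in $|z|<R$, and write $\log f(z)=\sum_{j\ge1}\ell_jz^j$. For $|z|\le R/2$ and $m\ge1$,
\[
 \Bigl|\log f(z)-\sum_{j\le m}\ell_jz^j\Bigr|\le N(|z|/R)^m .
\]
Moreover, $\ell_1,\dots,\ell_m$ can be computed in $O(m^2)$ operations from the coefficients of $f$ of degree at most $m$.
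\end{lemma}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
For $0<p\le1$, call a random array $(a_{xy})$ \emph{$p$-bounded} if its entries, one for each unordered pair, are independent and satisfy
\[
 \E a_{xy}=0,\qquad |a_{xy}|\le1/p,\qquad \E|a_{xy}|^2\le1/p .
\]
The array \eqref{eq:centre} is $p$-bounded when $G\sim G(n,p)$. All three theorems rest on the following statement.

\begin{proposition}\label{prop:zero}
For every $\Delta\ge1$ there is $C_0$ such that the following holds for all sufficiently large $n$, all $d,R\ge1$, and every $p$-bounded array.
\begin{enumerate}
\item[(i)] If $p\ge C_0R^4(\log n/n)^{1/d}$ and $H\in\cH(n,\Delta,d)$, then with probability at least $1-1/n$ the polynomial $Q_H$ has no zero in $|z|<R$.
\item[(ii)] If $p\ge C_0R^4(\log^2 n/n)^{1/d}$, then with probability at least $1-1/n$ this holds for all $H\in\cH(n,\Delta,d)$ simultaneously.
\end{enumerate}
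\end{proposition}

\begin{proof}
Put $b=\lceil\log n\rceil$. Let $k=2$ in case (i) and $k=2b$ in case (ii), and set
\[
 D=2kb\Delta,\qquad \theta=\frac{(D/n)^{1/d}}p,\qquad
 \eta=18\cdot2^\Delta \e^{\Delta+2}\theta^{1/4}.
\]
In both cases $\theta\le16\Delta/(C_0R^4)$. We may therefore choose $C_0$ so that $\theta\le1/4$ and $2\e^8\eta\le1/R$. In particular, $D\le n$ and $\eta\le1$.

\medskip\noindent\emph{Short tests.}
A \emph{profile} is a sequence $\mathbf s=(s_0,s_1,\dots,s_r)$ of integers in $[2,n]$ with $1\le r\le2b$. Its \emph{mass} is $m=s_1+\dots+s_r$. A \emph{test} with this profile is a tuple
\[
 \tau=(S,T;F_1,\dots,F_r;T').
\]
Here $S\subseteq V$ and $T\subseteq[n]$ have size $s_0$, and $T'\subseteq[n]$ has size $s_r$. Each $F_i$ is a graph on $s_i$ vertices of $V$, none isolated, with maximum degree at most $\Delta$ and $1$-density at most $d$. Put $V(F_0)=S$. Call a component of $F_i$ \emph{free} if it is disjoint from $V(F_{i-1})$, and let $j_i$ be the number of free components of $F_i$.

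Given injections $\phi_i\colon V(F_i)\to[n]$ for $i\in[r]$, write $T_i$ for the image of $\phi_i$, and put $T_0=T$. Call $(\phi_1,\dots,\phi_r)$ \emph{admissible} if $T_r=T'$ and, for each $i$, the image of every free component of $F_i$ intersects $T_{i-1}$. When all $F_i$ are subgraphs of $H$, this says that the layers $(F_i,\phi_i)$ form a heap over $(S,T)$ whose last image is $T'$. Define
\[
 Y_\tau=n^{-m}\sum_{(\phi_i)\text{ admissible}}\ \prod_{i=1}^r\ \prod_{uu'\in E(F_i)}a_{\phi_i(u)\phi_i(u')} .
\]
This variable does not depend on $H$. Let $N_H(\mathbf s,S,T)$ be the sum of $|Y_\tau|$ over the tests with profile $\mathbf s$ that start with $(S,T)$ and have $F_1,\dots,F_r\subseteq H$. Define
\[
 \cE_H=\bigl\{N_H(\mathbf s,S,T)\le n^{4(s_0+s_r)}\eta^m\text{ for all }\mathbf s,S,T\bigr\}.
\]

\medskip\noindent\emph{From short tests to all heaps.}
We claim that on $\cE_H$ the polynomial $Q_H$ has no zero in $|z|<R$. Fix integers $t_1,\dots,t_h\in[2,n]$ with sum $v$, and consider the heaps over $(V,[n])$ whose layers have these sizes, in this order. Split $[h]$ into consecutive blocks of $b$ indices and a remainder of fewer than $b$ indices. From each full block select one index minimizing $t_i$. Call the selected indices, together with $1$ and $h$, the \emph{cuts}. Consecutive cuts differ by at most $2b$, and
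\begin{equation}\label{eq:cuts}
 \sum_{i\text{ a cut}}t_i\le \frac vb+2n .
\end{equation}

Group the heaps by their first layer $X_1$, the graphs $F_2,\dots,F_h$ of the other layers, and the image sets at the cuts. Within a group the sign $\prod_i(-1)^{c(X_i)}$ is constant. Each pair $i<i'$ of consecutive cuts determines a test, made of the support of layer $i$, the graphs $F_{i+1},\dots,F_{i'}$, and the image set at $i'$. A layer constrains its successor only through its support, so the maps belonging to different tests can be chosen independently. The total weight of the group is therefore $\pm w(X_1)\prod_\tau Y_\tau$, with one factor for each of these tests.

Take absolute values and sum over the groups, starting with the last test and working backwards. Each step is bounded by $\cE_H$. Every cut is an end of at most two tests, and the masses of the tests add up to $v-t_1\ge v-n$. Put $A=\sum_X|w(X)|$. By \eqref{eq:cuts} and $n^{1/b}\le\e$, the total weight of the heaps with layer sizes $t_1,\dots,t_h$ has modulus at most
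\[
 A\,n^{8(v/b+2n)}\eta^{v-n}\le A\,n^{16n}\eta^{-n}(\e^8\eta)^v .
\]
At most $2^v$ sequences of sizes have sum $v$. By Lemma~\ref{lem:heaps}, the coefficient of $z^v$ in $1/Q_H$ thus has modulus at most $An^{16n}\eta^{-n}R^{-v}$. The prefactor does not depend on $v$, so this series converges in $|z|<R$. Its product with $Q_H$ equals $1$ there, which proves the claim.

\medskip\noindent\emph{Moments of one test.}
For a test $\tau$, put $\beta_\tau=\prod_{i=1}^r(s_{i-1}/n)^{j_i}$. We show that
\begin{equation}\label{eq:moment}
 \bigl(\E|Y_\tau|^k\bigr)^{1/k}\le\beta_\tau\,(3\theta^{1/4})^m .
\end{equation}
Fix an order on $V$. Given an admissible sequence, the \emph{anchor} of a free component of $F_i$ is its first vertex with image in $T_{i-1}$. If $i=1$, record this image. If $i\ge2$, record the unique vertex of $F_{i-1}$ that has the same image under $\phi_{i-1}$. The anchors and these records form the \emph{pattern} of the sequence. There are at most $2^m\prod_i s_{i-1}^{j_i}$ patterns.

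Fix a pattern, and let $Y$ be the corresponding part of $Y_\tau$. Put $j=\sum_ij_i$ and $M=\sum_ie(F_i)$, and note that $M\ge m/2$. Generate random maps $\psi_i\colon V(F_i)\to[n]$ for $i=1,\dots,r$ in turn, independently of the array. Anchors are placed as the pattern prescribes, and the other $m-j$ vertices are placed independently and uniformly. Then
\[
 Y=n^{-j}\,\E_\psi\Bigl[\mathbf 1_{\{\psi\text{ is admissible and has this pattern}\}}\prod_i\prod_{uu'\in E(F_i)}a_{\psi_i(u)\psi_i(u')}\Bigr].
\]
Expand $|Y|^k=Y^{k/2}\,\overline Y^{k/2}$ using $k$ independent copies of $\psi$. Listing the copies one after another gives $kr$ maps, defined on graphs with $kM$ edges in all. Only outcomes in which every map is injective contribute.

Call one of these $kM$ edges \emph{repeated} if its image is also the image of an edge under an earlier map. A pair $xy$ that is used $t\ge2$ times accounts for $t-1\ge t/2$ repeated edges, and $\E|a_{xy}|^t\le p^{-(t-1)}$. If some pair is used exactly once, the expectation over the array is zero. Hence, if $I$ is the set of repeated edges, this expectation has modulus at most $p^{-|I|}$, and it vanishes unless $|I|\ge kM/2$.

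We next show that, for every fixed set $I$ of edges,
\begin{equation}\label{eq:overlap}
 \Pr(\text{all maps are injective and all edges of $I$ are repeated})\le(D/n)^{|I|/d}.
\end{equation}
This is the usual spanning-forest count for overlapping copies, as in~\cite{Riordan,FKNP}. Consider one of the maps, and condition on the earlier ones, assuming that they are injective. The images of their edges form a graph $U$ of maximum degree at most $kr\Delta\le D$. This is the point at which the shortness of the test is used.

Let $I'$ be the part of $I$ in the current graph. By the bound on the $1$-density, $I'$ contains a forest with at least $|I'|/d$ edges. Each tree of this forest contains at most one anchor. Root the tree at its anchor if it has one, and arbitrarily otherwise, and expose the images outwards from the roots. Every non-root vertex is placed uniformly, and it must land in the $U$-neighbourhood of the image of its parent. This has conditional probability at most $D/n\le1$. Multiplying over the forest edges, and then over the maps, proves \eqref{eq:overlap}.

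Summing over $I$ now gives
\[
 \E|Y|^k\le n^{-kj}\sum_{|I|\ge kM/2}\theta^{|I|}\le n^{-kj}(2\sqrt\theta)^{kM}\le n^{-kj}(2\sqrt\theta)^{km/2}.
\]
Since $2\sqrt2<3$, Minkowski's inequality over the patterns yields \eqref{eq:moment}.

\medskip\noindent\emph{The union bound.}
Fix $H$, a profile, and $F_{i-1}$. To specify $F_i\subseteq H$, first choose one root in each component, taking it in $V(F_{i-1})$ if the component is not free. If there are $j_i$ free components, the set of roots has at most $2^{s_{i-1}}\binom n{j_i}$ possibilities. Then explore from the roots, stating for each of the $s_i$ vertices which of its edges in $H$ belong to $F_i$. It follows that
\[
 \sum_{F_i}(s_{i-1}/n)^{j_i}\le2^{s_{i-1}}2^{\Delta s_i}\sum_{l\ge0}\binom nl(s_{i-1}/n)^l\le6^{s_{i-1}}2^{\Delta s_i}.
\]
There are at most $n^{s_r}$ choices of $T'$. Summing over the tests that occur in $N_H(\mathbf s,S,T)$, and using $n\ge6$, we obtain
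\begin{equation}\label{eq:sum}
 \sum_\tau\beta_\tau(3\theta^{1/4})^m\le n^{s_0+s_r}\bigl(18\cdot2^\Delta\theta^{1/4}\bigr)^m .
\end{equation}
Put $\lambda=n^{3s_0}\e^{(\Delta+2)m}$. The event $\cE_H$ holds if every $N_H(\mathbf s,S,T)$ is at most $\lambda$ times the right side of \eqref{eq:sum}.

In case (i), the right side of \eqref{eq:sum} bounds $\E N_H(\mathbf s,S,T)$, by \eqref{eq:moment}. For given $s_0$ and $m$ there are at most $2^mn^{2s_0}$ triples $(\mathbf s,S,T)$. Markov's inequality gives
\[
 \Pr(\cE_H^c)\le\sum_{s_0\ge2}\sum_{m\ge2}2^mn^{-s_0}\e^{-(\Delta+2)m}\le\frac1n .
\]

In case (ii), call a test \emph{bad} if $|Y_\tau|>\lambda\beta_\tau(3\theta^{1/4})^m$. By \eqref{eq:moment} and $k\ge2\log n$, a test is bad with probability at most $\lambda^{-k}\le n^{-3s_0-2(\Delta+2)m}$. A graph $F_i$ is determined by listing each of its vertices with $\Delta$ neighbours, repetitions allowed. So there are at most $2^mn^{2s_0+(\Delta+2)m}$ tests with given $s_0$ and $m$. The probability that some test is bad is therefore at most
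\[
 \sum_{s_0\ge2}\sum_{m\ge2}2^mn^{-s_0-(\Delta+2)m}\le\frac1n .
\]
If no test is bad, then \eqref{eq:sum} shows that $\cE_H$ holds for every $H\in\cH(n,\Delta,d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:zero} to the array \eqref{eq:centre} with $R=(L/C_0)^{1/4}$, using (ii) for the first assertion and (i) for the last. Take $C$ so large that $R/4\ge L^{1/8}\ge2$. Suppose that $Q_H$ has no zero in $|z|<R$. By Lemma~\ref{lem:szego},
\[
 f(z)=\sum_{j=0}^n\frac{q_j(nz)^j}{(n)_j}
\]
has no zero in $|z|<L^{1/8}$. By \eqref{eq:emb}, we have $\emb(H,G)=n!\,p^{e(H)}f(1)$.

Put $m=\lceil8\log(n/\eps)/\log L\rceil$. Compute the $q_j$ with $j\le m$ by listing all layers of size at most $m$, which takes time $n^{O(m)}$. Lemma~\ref{lem:taylor} then gives $\log f(1)$ with error at most $nL^{-m/8}\le\eps$. Since $L\le n$, we have $m\le9\log(n/\eps)/\log L$, and the bound on the running time follows.
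\end{proof}

\section{Proof of Theorem~\ref{thm:ham}}
When the pieces are trees, the coefficients of $\log Q_H$ can be estimated by sampling. We grow pieces by percolation, a device also used in~\cite{BCP}. We then recover the count from an integral of the kind familiar for rook and matching polynomials~\cite{Godsil}.

\begin{proof}[Proof of Theorem~\ref{thm:ham}]
If $\eps<2^{-n/2}$, compute the count exactly from
\[
 \emb(H,G)=\sum_{U\subseteq[n]}(-1)^{n-|U|}\hom(H,G[U]).
\]
Homomorphisms from a cycle or a forest can be counted in polynomial time, so this takes time $2^nn^{O(1)}$, which is polynomial in $n/\eps$. Assume from now on that $\eps\ge2^{-n/2}$ and that $n$ is large.

The $1$-density of $H$ is at most $d=n/(n-1)$, and $(\log n/n)^{1/d}\le2\log n/n$. Use the array \eqref{eq:centre}. For large $C$, Proposition~\ref{prop:zero}(i) and the Chernoff bound show that, with probability $1-o(1)$, the polynomial $Q_H$ has no zero in $|z|<100$ and $G$ has maximum degree at most $2np$. Fix such a graph $G$. Then $\sum_y|a_{xy}|\le3n$ for every $x$.

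\medskip\noindent\emph{Reduction to a few coefficients.}
Let $P(x)=x^nQ_H(n/x)$. By \eqref{eq:emb},
\[
 \emb(H,G)=p^{e(H)}\int_0^\infty P(x)\e^{-x}\,dx .
\]
The polynomial $P$ is real and monic of degree $n$, and its zeros have modulus at most $n/100$. Hence $P(x)\ge(x-n/100)^n$ for $x\ge n/100$, and $|P(x)|\le(x+n/100)^n$ for $x\ge0$. The integral over $[n/100,\infty)$ is therefore at least $\e^{-n/100}n!\ge(0.36n)^n$. The integral of $|P(x)|\e^{-x}$ is at most $(0.11n)^n$ over $[0,n/10]$, and at most $2(20\e^{-10}n)^n$ over $[10n,\infty)$. So restricting to $[n/10,10n]$ causes a relative error of at most $2^{-n}$.

On this interval the integrand is positive, and its logarithmic derivative has modulus at most $1+1/0.09<13$. A Riemann sum of mesh at most $\eps/52$ thus approximates the integral within a factor $\e^{\eps/4}$. It remains to find $\log Q_H(z)$ for $0<z\le10$ with error at most $\eps/2$.

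Write $\log Q_H(z)=\sum_j\ell_jz^j$, and put $m=\lceil\log_{10}(4n/\eps)\rceil$, so that $m<n$. By Lemma~\ref{lem:taylor}, truncation at degree $m$ costs at most $\eps/4$. It suffices to estimate each $\ell_j$ with $j\le m$ with error at most $20^{-j}\eps/4$.

\medskip\noindent\emph{Sampling a coefficient.}
Call a heap over $(V,[n])$ a \emph{pyramid} if its first layer is a single piece. Since the size of a layer is the sum of the sizes of its pieces,
\[
 zQ_H'(z)=\sum_{X\text{ a single piece}}v(X)w(X)z^{v(X)}Q_H^{\supp X}(z).
\]
Dividing by $Q_H$ and applying Lemma~\ref{lem:heaps} gives
\begin{equation}\label{eq:pyramid}
 \ell_j=-\frac1j\sum_{\Pi}v(X_1)\,w(\Pi),
\end{equation}
where $\Pi=(X_1,X_2,\dots)$ ranges over the pyramids of size $j$. As $j<n$, all their pieces are trees.

To \emph{grow} a piece from a pair $(u,x)\in V\times[n]$, keep each edge of $H$ independently with probability $1/2$, and let $F$ be the component of $u$. Abort unless $2\le v(F)\le j$. Map $u$ to $x$ and proceed outwards along $F$. If a vertex has image $x'$, send each of its children independently to $y\ne x'$ with probability $|a_{x'y}|/(3n)$, and abort with the remaining probability. A given piece $X$ of size at most $j$ that maps $u$ to $x$ is produced with probability at least
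\[
 n\,(3\cdot2^\Delta)^{-v(X)}|w(X)|.
\]

To generate a pyramid, first grow a piece from a uniformly random pair. Given a layer with support $(S,T)$, mark each element of $S$ and of $T$ independently with probability $1/2$. Stop if nothing is marked. Otherwise complete each marked element to a pair in $V\times[n]$ by choosing the other coordinate uniformly, and grow one piece from each pair. These pieces form the next layer. Abort if at any stage the result is not a layer with exactly these pieces, or if the total size exceeds $j$.

We also abort unless every piece starts as follows. The first piece must be grown from its first vertex. A later piece that has a vertex in $S$ must be grown from the mark on its first such vertex. Any other later piece must be grown from the mark on $\phi(u)\in T$, where $u$ is its first vertex with image in $T$.

Under these rules a pyramid $\Pi$ of size $j$ determines all the marks and starting pairs. Its probability $\pi(\Pi)$ of being generated is thus an explicit product. The marks contribute $4^{-j}$, the first starting pair contributes $n^{-2}$, and each later one contributes $n^{-1}$. Hence
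\[
 \pi(\Pi)\ge n^{-1}(12\cdot2^\Delta)^{-j}|w(\Pi)| .
\]
Output $-v(X_1)w(\Pi)/(j\pi(\Pi))$ if the procedure stops with a pyramid $\Pi$ of size $j$, and output zero otherwise. By \eqref{eq:pyramid}, the output has mean $\ell_j$. Its modulus is at most $n(12\cdot2^\Delta)^j$. Since $m=O(\log(n/\eps))$, Chebyshev's inequality shows that averaging $(n/\eps)^{O(\Delta)}$ independent outputs gives the required accuracy with failure probability at most $1/(4m)$. A union bound over $j\le m$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:per}}

\begin{proof}[Proof of Theorem~\ref{thm:per}]
For (a), apply Proposition~\ref{prop:zero}(i) to a perfect matching $H$ on $2n$ vertices, with $\Delta=d=R=1$ and $p=C_0\log(2n)/(2n)$. For $x,y\in[n]$, set
\[
 a_{x,n+y}=p^{-1/2}\,W_{xy}\mathbf 1_{\{|W_{xy}|\le p^{-1/2}\}},
\]
and let all other entries be zero. The Gaussian distribution is symmetric, so this array is $p$-bounded. With probability $1-o(1)$, no entry is truncated and $Q_H$ has no zero in $|z|<1$. Assume this.

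Let $\sigma_j$ be the sum of the permanents of all $j\times j$ submatrices of $W$. Each matching of $j$ pairs in $[2n]$ is the image of exactly $2^j(n)_j$ layers. Therefore
\[
 Q_H(z)=\sum_{j=0}^n(n)_j\,\sigma_j\Bigl(\frac{z^2}{2n^2\sqrt p}\Bigr)^j ,
\]
and $\sum_j(n)_j\sigma_jt^j$ has no zero in $|t|<1/(2n^2\sqrt p)$. Two applications of Lemma~\ref{lem:szego} show that
\begin{equation}\label{eq:per}
 f(t)=\sum_{j=0}^n\frac{\sigma_jt^j}{(n)_j}=\frac{\per(J+tW)}{n!}
\end{equation}
has no zero in $|t|<1/(32\sqrt p)$. Thus $\rho(W)\le32\sqrt p\le C\sqrt{\log n/n}$.

For the algorithm, note that $\per(\mu J+W)=n!\,\mu^nf(1/\mu)$ and that $\sigma_j$ can be computed in time $n^{O(j)}$. Apply Lemma~\ref{lem:taylor} at $1/\mu$. In the first range of $\mu$ it suffices to take $m=\lceil\log_2(n/\eps)\rceil$, and in the second $m=O(1+\log(n/\eps)/(\gamma\log n))$.

For (b), let $W^{i,s}$ be obtained from $W$ by adding $s\in\mathbb C$ to every entry of row $i$. First fix $W$ and $i$. Since the permanent is linear in row $i$,
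\[
 \frac{\per(J+tW^{i,s})}{n!}=f(t)+st\,g(t),
\]
where $f$ is as in \eqref{eq:per}, and $g$ is a polynomial that does not depend on $s$ and has $g(0)=1$. The left side also equals $\prod_{l=1}^n(1-\zeta_lt)$, where the $\zeta_l$ are the zeros of $\per(zJ+W^{i,s})$. Comparing coefficients of $t^k$ in
\[
 \sum_l\log(1-\zeta_lt)=\log f(t)+\log\bigl(1+st\,g(t)/f(t)\bigr)
\]
shows that $(-1)^k\sum_l\zeta_l^k$ is a monic polynomial in $s$ of degree $k$. Its modulus is at most $nr^k$ whenever $\rho(W^{i,s})\le r$. By a theorem of P\'olya (see \cite[Sections~5.2--5.3]{Ransford}), the set on which a monic polynomial of degree $k$ has modulus at most $M$ has area at most $\pi M^{2/k}$. Letting $k\to\infty$, we find that $\{s:\rho(W^{i,s})\le r\}$ has area at most $\pi r^2$.

Now let $W$ be random. Independently choose $i$ uniformly in $[n]$ and $s$ uniformly in the disc $|s|\le\frac12\sqrt{\log n/n}$. The area bound gives
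\[
 \Pr\bigl(\rho(W^{i,s})\le\delta\sqrt{\log n/n}\bigr)\le4\delta^2 .
\]
For fixed $s$, the law of $W^{i,s}$ has density $\frac1n\sum_x\Lambda_x$ with respect to the law of $W$, where
\[
 \Lambda_x=\exp\Bigl(2\operatorname{Re}\Bigl(\bar s\sum_yW_{xy}\Bigr)-n|s|^2\Bigr).
\]
The $\Lambda_x$ are independent, with mean $1$ and second moment $\e^{2n|s|^2}\le\sqrt n$. The density therefore has variance at most $n^{-1/2}$, and the two laws are within $n^{-1/4}$ in total variation. This proves (b).
\end{proof}

\section{Concluding remarks}
\subsection{Reducing the edge probability}
Theorem~\ref{thm:ham} needs a large constant $C$, so it leaves open the range between the Hamiltonicity threshold and $C\log n/n$. The logarithm in Proposition~\ref{prop:zero}(i) cannot be removed when $d=1$. If the proposition held for some $p=o(\log n/n)$, the proof of Theorem~\ref{thm:per}(a) would contradict part (b). For the same reason, interpolation in a zero-free disc cannot handle permanents with mean $o(\sqrt{\log n/n})$. In particular, our results do not address the conjectured hardness at mean zero.

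For general $H$, Theorem~\ref{thm:main} gives only quasipolynomial time when $L$ is a power of $\log n$. The sampler used for Theorem~\ref{thm:ham} relies on the pieces being trees. We do not know whether polynomial time is possible for every bounded-degree $H$ in this range.

\subsection{Finding a copy}
The algorithms estimate the number of embeddings without producing one. The standard reduction from sampling to counting fixes the images of the vertices one at a time. It does not apply here, because the host that remains late in the process is conditioned on the earlier choices and is too sparse for Proposition~\ref{prop:zero}. We know of no polynomial-time algorithm that finds a $K_{\Delta+1}$-factor in $G(n,n^{-2/(\Delta+1)+\gamma})$ for $\Delta\ge2$ and arbitrarily small $\gamma>0$. It would be interesting to decide whether finding such a factor is harder than counting them.

\begin{thebibliography}{99}

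\bibitem{AA} S.~Aaronson and A.~Arkhipov, The computational complexity of linear optics, \emph{Theory Comput.} 9 (2013), 143--252.

\bibitem{Barvinok} A.~Barvinok, \emph{Combinatorics and Complexity of Partition Functions}, Springer, 2016.

\bibitem{BCP} A.~Blanca, S.~Cannon and W.~Perkins, Fast and perfect sampling of subgraphs and polymer systems, \emph{ACM Trans. Algorithms} 20 (2024).

\bibitem{CF} P.~Cartier and D.~Foata, \emph{Probl\`emes combinatoires de commutation et r\'earrangements}, Lecture Notes in Math.~85, Springer, 1969.

\bibitem{CW} Y.~Chen and Y.~Wang, Quadratic-size random permutations are universal, arXiv preprint, October 2026.

\bibitem{Cont2} \emph{Containers meets Park--Pham}, arXiv:2612.07914, 2026.

\bibitem{DFJ} M.~Dyer, A.~Frieze and M.~Jerrum, Approximately counting Hamilton paths and cycles in dense graphs, \emph{SIAM J. Comput.} 27 (1998), 1262--1272.

\bibitem{EM} L.~Eldar and S.~Mehraban, Approximating the permanent of a random matrix with vanishing mean, \emph{Proc. 59th FOCS} (2018), 23--34.

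\bibitem{FKL} A.~Ferber, G.~Kronenberg and K.~Luh, Optimal threshold for a random graph to be $2$-universal, \emph{Trans. Amer. Math. Soc.} 372 (2019), 4239--4262.

\bibitem{FN} A.~Ferber and R.~Nenadov, Spanning universality in random graphs, \emph{Random Structures Algorithms} 53 (2018), 604--637.

\bibitem{FKNP} K.~Frankston, J.~Kahn, B.~Narayanan and J.~Park, Thresholds versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021), 475--495.

\bibitem{FJMRW} A.~Frieze, M.~Jerrum, M.~Molloy, R.~Robinson and N.~Wormald, Generating and counting Hamilton cycles in random regular graphs, \emph{J. Algorithms} 21 (1996), 176--198.

\bibitem{FM} A.~Frieze and C.~McDiarmid, Algorithmic theory of random graphs, \emph{Random Structures Algorithms} 10 (1997), 5--42.

\bibitem{FS} A.~Frieze and S.~Suen, Counting the number of Hamilton cycles in random digraphs, \emph{Random Structures Algorithms} 3 (1992), 235--241.

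\bibitem{FK} M.~F\"urer and S.~P.~Kasiviswanathan, Approximately counting embeddings into random graphs, \emph{Combin. Probab. Comput.} 23 (2014), 1028--1056.

\bibitem{GK} R.~Glebov and M.~Krivelevich, On the number of Hamilton cycles in sparse random graphs, \emph{SIAM J. Discrete Math.} 27 (2013), 27--42.

\bibitem{Godsil} C.~D.~Godsil, \emph{Algebraic Combinatorics}, Chapman \& Hall, 1993.

\bibitem{Janson} S.~Janson, The numbers of spanning trees, Hamilton cycles and perfect matchings in a random graph, \emph{Combin. Probab. Comput.} 3 (1994), 97--126.

\bibitem{JSV} M.~Jerrum, A.~Sinclair and E.~Vigoda, A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries, \emph{J. ACM} 51 (2004), 671--697.

\bibitem{JJL} Z.~Ji, Z.~Jin and P.~Lu, Approximating permanent of random matrices with vanishing mean: made better and simpler, \emph{Proc. 32nd SODA} (2021), 959--975.

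\bibitem{JKV} A.~Johansson, J.~Kahn and V.~Vu, Factors in random graphs, \emph{Random Structures Algorithms} 33 (2008), 1--28.

\bibitem{KL} F.~Koehler and P.~K.~Leung, Approximating the permanent of a random matrix with polynomially small mean: zeros and universality, arXiv preprint, 2026.

\bibitem{Ransford} T.~Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\bibitem{Rasmussen} L.~E.~Rasmussen, Approximating the permanent: a simple approach, \emph{Random Structures Algorithms} 5 (1994), 349--361.

\bibitem{Riordan} O.~Riordan, Spanning subgraphs of random graphs, \emph{Combin. Probab. Comput.} 9 (2000), 125--148.

\bibitem{Szego} G.~Szeg\H{o}, Bemerkungen zu einem Satz von J.~H.~Grace \"uber die Wurzeln algebraischer Gleichungen, \emph{Math. Z.} 13 (1922), 28--55.

\bibitem{Cont1} \emph{Universality in random graphs via containers}, arXiv:2612.11595, 2026.

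\bibitem{Viennot} G.~X.~Viennot, Heaps of pieces, I: basic definitions and combinatorial lemmas, in \emph{Combinatoire \'enum\'erative}, Lecture Notes in Math.~1234, Springer, 1986, 321--350.

\end{thebibliography}
\end{document}
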